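\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\allowdisplaybreaks[2]

\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\A{\mathcal{A}}
\def\CC{\mathcal{C}}
\def\GG{\mathcal{G}}
\def\PP{\mathcal{P}}
\def\YY{\mathcal{Y}}
\def\g{\mathfrak{g}}
\def\h{\mathfrak{h}}
\def\jet{\operatorname{jet}}
\def\lsp{\operatorname{span}}
\def\Ad{\operatorname{Ad}}
\renewcommand{\theenumi}{\alph{enumi}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Exel systems and compactly supported wavelets]
{Exel systems, orthonormal bases, and smooth compactly supported wavelets for every dilation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
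An integer dilation matrix $B$ determines an Exel system, and wavelets for $B$ come from orthonormal bases in the Hilbert module of this system. We show that the module always has polynomial bases whose wavelets are as smooth as we please. Thus for every $B$ and every $r$ there is a real, compactly supported orthonormal wavelet of class $C^r$, with one scaling function and $|\det B|-1$ generators. We also construct Meyer wavelets of the same shape for every $B$. Using Exel systems over noncommutative group algebras, we extend the first result to every expanding endomorphism of a lattice in a simply connected nilpotent Lie group.
\end{abstract}

\maketitle

\section{Introduction}

Two families of orthonormal wavelets on the line appear in every textbook. Those of Meyer have smooth, compactly supported Fourier transforms \cite{M}. Those of Daubechies are themselves compactly supported, and can be given any finite number of derivatives \cite{D}. Both are built for the dilation $x\mapsto 2x$. In $\R^d$ the natural dilations are the \emph{dilation matrices}: the integer matrices $B$ whose eigenvalues all have modulus greater than $1$. With $N=|\det B|$, one looks for functions $\psi_1,\dots,\psi_{N-1}$, derived from a single scaling function, such that
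\[
\big\{N^{j/2}\psi_l(B^jx-k):1\leq l\leq N-1,\ j\in\Z,\ k\in\Z^d\big\}
\]
is an orthonormal basis for $L^2(\R^d)$. It is an old question whether the two families have analogues for every $B$.

Daubechies's method rests on the Fej\'er--Riesz theorem, which fails in several variables. Smooth compactly supported wavelets have been constructed for special matrices, mostly by reducing to one variable \cite{CD,BW}. For the quincunx matrix $\left(\begin{smallmatrix}1&-1\\1&1\end{smallmatrix}\right)$, a filter of Kova\v{c}evi\'c and Vetterli gives a continuous wavelet \cite{KV,V}, but the existence of a compactly supported orthonormal example of class $C^1$ is recorded as unknown in \cite{HJSZ}. For some matrices there are not even wavelets of Haar type \cite{LW}. For general $B$ one can get any finite smoothness by giving up compact support \cite{B1,H}, or by settling for a tight frame \cite{GR,H}. Meyer wavelets with $N-1$ generators were constructed in dimension two by Bownik and Speegle \cite{BS}, and Schwartz-class wavelets for general $B$ are among the open problems in \cite{BRz}. Bownik has since obtained Meyer wavelets for all rational dilations, by allowing several scaling functions \cite{B2}.

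These are questions about Exel's crossed product by an endomorphism \cite{E}. The matrix $B$ gives an endomorphism $\alpha$ of $C(\T^d)$, a transfer operator $L$, and a Hilbert module $M_L$. The filter banks of wavelet theory are the orthonormal bases in $M_L$ \cite{PR}, and they give Cuntz families in $C(\T^d)\rtimes_{\alpha,L}\N$. Ionescu and Muhly \cite{IM} proposed this algebra and its groupoid as a setting for constructing wavelets (see also \cite{BJ,BLPRR}). Their work led an Huef and Raeburn to the comparison of Exel and Stacey crossed products in \cite{aHR}, where the systems of dilation matrices appear in Example~4.3, and orthonormal bases in Appendix~B. It is easy to write down some basis for $M_L$. What one wants to know is whether there are bases which give good wavelets.

Our purpose is to show that there always are. We prove:
\begin{itemize}
\item Every dilation matrix has real Meyer wavelets with one scaling function and $N-1$ generators (Theorem~\ref{Meyer}).
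\item For every $r$, every dilation matrix has real, compactly supported wavelets of class $C^r$ with one scaling function and $N-1$ generators (Theorem~\ref{Daub}).
\item The same is true for every expanding endomorphism of a lattice in a simply connected nilpotent Lie group (Theorem~\ref{nil}).
\end{itemize}
As far as we know, the second statement is new already for the quincunx matrix and $r=1$, and the third is new for the Heisenberg group. The closest result for nilpotent groups is that of Lemari\'e \cite{Le}, who constructed exponentially decaying spline wavelets on stratified groups. Unlike Daubechies, we get no estimate for the size of the supports.

The proofs have two parts. We first find a filter which is not a polynomial, but whose smoothness is expressed by an inequality which survives perturbation. We then approximate it by polynomial filters, keeping exact orthonormality and finitely many Taylor coefficients (Theorem~\ref{approx}). In one variable, such approximations were obtained by Lawton \cite{La}, building on the density of polynomial loops in loop groups \cite{PS}. Our polynomial bases are products of rotations and delays, as in the cascade structures of \cite{KV}. In the nilpotent case the first filter comes from minimising an energy, an idea which we take from spline theory \cite{Le} and variational subdivision \cite{Ko}. The estimates needed there are in an appendix.

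\section{Exel systems of expanding automorphisms}\label{setup}

Throughout, $G$ is a nontrivial connected, simply connected nilpotent Lie group with Lie algebra $\g$, and $\Lambda$ is a lattice in $G$. We fix an automorphism $\theta$ of $G$ such that $\theta(\Lambda)\subset\Lambda$ and every eigenvalue of $d\theta$ has modulus greater than $1$, and we set $N:=[\Lambda:\theta(\Lambda)]=|\det d\theta|\geq2$. Readers who care only about $\R^d$ can take $(G,\Lambda,\theta)=(\R^d,\Z^d,B)$ and stop at the end of \S\ref{sec-matrices}.

We choose an inner product on $\g$ for which $\rho:=\|d\theta^{-1}\|<1$, and set $\mu:=\|d\theta\|$. We write $|x|$ for the distance from $x$ to $e$ in the corresponding right-invariant Riemannian metric. Then $|xy|\leq|x|+|y|$ and $|\theta^{-1}(x)|\leq\rho|x|$. We also fix a finite symmetric generating set $\Sigma$ for $\Lambda$. Since $\Lambda$ is cocompact, the word length $\ell(g)$ is comparable to $|g|$.

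For a function $F$ on $G$ and $g\in\Lambda$ we write $F_g(x)=F(xg^{-1})$. The formula $DF=N^{1/2}F\circ\theta$ defines a unitary operator on $L^2(G)$. A \emph{scaling function} is a function $\phi\in L^2(G)$ such that the $\phi_g$ are orthonormal, their closed span $V_0$ is contained in $DV_0$, and the spaces $D^jV_0$ for $j\in\Z$ have dense union and trivial intersection. A \emph{wavelet associated to $\phi$} is a family $\psi_1,\dots,\psi_{N-1}$ whose translates are an orthonormal basis for $DV_0\ominus V_0$. The functions $D^j((\psi_l)_g)$ are then an orthonormal basis for $L^2(G)$.

We let $C^*(\Lambda)$ act on $\ell^2(\Lambda)$ by left convolution. There is an endomorphism $\alpha$ of $C^*(\Lambda)$ such that $\alpha(g)=\theta(g)$ for $g\in\Lambda$. Composing the conditional expectation onto its range with $\alpha^{-1}$ gives a transfer operator $L$; on functions, $L(a)=a\circ\theta$. The module $M_L$ of the Exel system $(C^*(\Lambda),\alpha,L)$ is $C^*(\Lambda)$, with
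\[
m\cdot a=m\alpha(a)\quad\text{and}\quad\langle m,m'\rangle=L(m^*m').
\]
A \emph{filter} is an element $m$ with $\langle m,m\rangle=1$. Representatives $k_0=e,k_1,\dots,k_{N-1}$ for $\Lambda/\theta(\Lambda)$ form an orthonormal basis for $M_L$. The \emph{coordinates} $\langle k_i,m\rangle$ identify $M_L$ with the columns $C^*(\Lambda)^N$, the filter $1$ with the first standard column $\epsilon_0$, and orthonormal bases $\{m_0,\dots,m_{N-1}\}$ with unitary matrices.

The map $\alpha$ extends to an isometry of $\ell^2(\Lambda)$, and for $m\in M_L$ we define an operator on $\ell^2(\Lambda)$ by $S_mf=m*\alpha(f)$. Then
\[
S_m^*S_{m'}=\langle m,m'\rangle\quad\text{and}\quad aS_mb=S_{am\alpha(b)}\quad\text{for $a,b\in C^*(\Lambda)$.}
\]
The $S_{k_i}$ are a Cuntz family, and hence so are the $S_{m_l}$ for any orthonormal basis $\{m_l\}$. (They are the images of the Cuntz family in $C^*(\Lambda)\rtimes_{\alpha,L}\N$ described in \cite[Proposition~B.1]{aHR}.) For $\phi\in L^2(G)$ and finitely supported $f$ we set $R_\phi f=\sum_gf(g)\phi_g$. The next result is the standard passage from filter banks to wavelets.

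\begin{prop}\label{Mallat}
Suppose that $\{m_0,\dots,m_{N-1}\}$ is an orthonormal basis for $M_L$, and that $R=R_\phi$ extends to an isometry of $\ell^2(\Lambda)$ into $L^2(G)$. Suppose that $R=DRS_{m_0}$ and that $\bigcup_jD^jR\ell^2(\Lambda)$ is dense. Then $\phi$ is a scaling function, and the $\psi_l:=DRm_l$ for $1\leq l\leq N-1$ are an associated wavelet.
\end{prop}

\begin{proof}
Set $V_0=R\ell^2(\Lambda)$. The Cuntz relations give $DV_0=\bigoplus_lDRS_{m_l}\ell^2(\Lambda)$. The summand with $l=0$ is $V_0$, and $DRS_{m_l}\delta_g=(\psi_l)_g$. It remains to see that $\bigcap_jD^jV_0=\{0\}$. If $F\in C_c(G)$ has support $E$, then the projection of $F$ on $D^{-j}V_0$ has squared norm
\[
\sum_g|(D^jF\,|\,\phi_g)|^2\leq\|F\|^2\int_{\theta^{-j}(E)}\sum_g|\phi_g(x)|^2\,dx.
\]
The integrand is locally integrable and the sets $\theta^{-j}(E)$ shrink to $e$, so this tends to $0$ as $j\to\infty$.
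\end{proof}

To get real wavelets we work with real coefficients. For $n\geq0$, let $\A_n$ be the real Banach $*$-algebra of functions $a:\Lambda\to\R$ with
\[
\|a\|_n:=\sum_g|a(g)|(1+\ell(g))^n<\infty,
\]
and set $\A=\bigcap_n\A_n$. Both $\alpha$ and $L$ preserve $\A$ and the group ring $\R[\Lambda]$. So an element of $M_L$ belongs to one of these algebras if and only if its coordinates do. Because $\Lambda$ has polynomial growth, the complexification of $\A$ is closed under the holomorphic functional calculus of $C^*(\Lambda)$ \cite{J1,J2}. We use only functions which are real on the real axis, and these preserve $\A$. When $\Lambda=\Z^d$, $\A$ consists of the smooth functions on $\T^d$ with real Fourier coefficients, and these facts are elementary.

\section{Polynomial orthonormal bases}

Let $I=\{a\in\R[\Lambda]:\sum_ga(g)=0\}$ be the augmentation ideal, and fix $n\geq1$. For $w=(s_1,\dots,s_n)\in\Sigma^n$ we set $\nabla_w=(s_1-1)\cdots(s_n-1)$. We write $\nabla f$ for the column $(\nabla_w*f)_{w\in\Sigma^n}$ of $n$th differences of a function $f$. The following form of Taylor's theorem is valid for every finitely generated group.

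\begin{lemma}\label{Taylor}
The algebra $\R[\Lambda]/I^n$ is finite-dimensional, and the quotient map extends to a bounded homomorphism $\jet:\A_n\to\R[\Lambda]/I^n$. There are bounded linear maps $b_w:\ker\jet\to\A_0$, preserving finite supports, such that $a=\sum_wb_w(a)\nabla_w$. In particular, there is a constant $C$ such that
\begin{equation}\label{Taylorest}
\|a*f\|_2\leq C\|a\|_n\|\nabla f\|_2\quad\text{for $a\in\ker\jet$ and $f\in\ell^2(\Lambda)$.}
\end{equation}
\end{lemma}

\begin{proof}
For each $g$ we choose a shortest word $g=s_1\cdots s_p$, and observe that $g=1+\sum_is_1\cdots s_{i-1}(s_i-1)$. Extending linearly gives maps $b_s$, which preserve finite supports and are bounded from $\A_k$ to $\A_{k-1}$ for each $k\geq1$, such that
\[
a=\Big(\sum_ga(g)\Big)1+\sum_{s\in\Sigma}b_s(a)(s-1).
\]
Applying this $n$ times gives $a=a'+\sum_wb'_w(a)\nabla_w$. Here $a'$ lies in the finite-dimensional space $F$ spanned by products of fewer than $n$ factors $s-1$, and $a'\in F$ and $b_w'(a)\in\A_0$ depend boundedly on $a\in\A_n$. So $\jet(a):=a'+I^n$ is a bounded extension of the quotient map, and it is multiplicative by density.

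Since $I=\sum_s\R[\Lambda](s-1)$, an induction gives $I^n=\sum_w\R[\Lambda]\nabla_w$. If $\jet(a)=0$, then $a'$ is in the finite-dimensional space $F\cap I^n$. We write each member of a basis for this space in the form $\sum_wc_w\nabla_w$, and absorb $a'$ into the sum.
\end{proof}

\begin{thm}\label{approx}
Suppose that $m^\flat\in\A$ is a filter which is joined to $1$ by a norm-continuous path of filters in $\A$. Then there is an orthonormal basis $\{m_l^\flat\}\subset\A$ for $M_L$ with $m_0^\flat=m^\flat$ and the following property. For every $n\geq1$ and $\varepsilon>0$, there is an orthonormal basis $\{m_l\}\subset\R[\Lambda]$ such that every coordinate $a$ of every $m_l-m_l^\flat$ satisfies
\[
\jet(a)=0\quad\text{and}\quad\|a\|_n<\varepsilon.
\]
\end{thm}

We call $X\in M_N(\A)$ \emph{special} if $X^*=-X$ and $\sum_iX_{ii}=0$. We write $E_{ij}$ for the matrix units, and extend $\jet$ and $\|\cdot\|_n$ to matrices. The heart of the proof is the following lemma.

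\begin{lemma}\label{expapprox}
Suppose that $X$ is special and $n\geq1$. Then there are unitaries $P_p\in M_N(\R[\Lambda])$ such that $\jet(P_p)=\jet(e^X)$ for all $p$ and $\|P_p-e^X\|_n\to0$.
\end{lemma}

\begin{proof}
Let $\YY$ consist of the matrices
\[
Y_{ij,g}=gE_{ij}-g^{-1}E_{ji}\quad\text{for $i\neq j$ and $g\in\Lambda$,}
\]
and their conjugates by scalar matrices in $SO(N)$. Each $Y\in\YY$ satisfies $Y^*=-Y$ and $Y^3=-Y$. Hence
\[
e^{tY}=1+(\sin t)Y+(1-\cos t)Y^2
\]
is a unitary in $M_N(\R[\Lambda])$. Let $\GG$ be the group generated by these unitaries.

The $Y_{ij,g}$ span the skew-adjoint matrices over $\R[\Lambda]$ with zero diagonal. We also have $Y_{ij,g}-Y_{ij,g^{-1}}=(g-g^{-1})(E_{ij}+E_{ji})$, and a rotation through $\pi/4$ conjugates this to $(g-g^{-1})(E_{ii}-E_{jj})$. So $\lsp\YY$ contains every special matrix over $\R[\Lambda]$. Truncating $X$ to balls therefore gives $X_p\in\lsp\YY$ with $\|X_p-X\|_n\to0$.

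Now consider the subspace
\[
\h=\lsp\{\jet(PYP^{-1}):P\in\GG,\ Y\in\YY\}
\]
of the finite-dimensional algebra $M_N(\R[\Lambda]/I^n)$. It is invariant under conjugation by $\jet(\GG)$, and this group contains the one-parameter group of each spanning element. Differentiating shows that $\h$ is a Lie algebra. Let $H$ be the connected Lie group of invertible elements with Lie algebra $\h$, in its Lie topology. Then $\jet(\GG)\subset H$. Choose $Z_1,\dots,Z_q$ of the form $PYP^{-1}$ whose jets are a basis for $\h$, and set
\[
\Psi(t)=e^{t_1Z_1}\cdots e^{t_qZ_q}\in\GG\quad\text{for $t\in\R^q$.}
\]
By the inverse function theorem, $\jet\circ\Psi$ is a homeomorphism of a neighbourhood of $0$ onto a neighbourhood of $1$ in $H$.

Since $\jet(X_p)\in\h$ converges to $\jet(X)$, we have $\jet(X)\in\h$, and $\jet(e^{X_p})\to\jet(e^X)$ in $H$. For a finite sum $\sum_it_iY_i$ with $Y_i\in\YY$, the Lie product formula says that
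\[
\exp\Big(\sum_it_iY_i\Big)=\lim_{k\to\infty}\Big(\prod_ie^{t_iY_i/k}\Big)^k.
\]
This holds in the Banach algebra $M_N(\A_n)$, and the corresponding formula for jets holds in the Lie group $H$. So there are $P_p'\in\GG$ such that $\|P_p'-e^X\|_n\to0$ and $\jet(P_p')\to\jet(e^X)$ in $H$. For large $p$ we can write $\jet(P_p')^{-1}\jet(e^X)=\jet(\Psi(t^{(p)}))$ with $t^{(p)}\to0$. Then $P_p:=P_p'\Psi(t^{(p)})$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{approx}]
Let $\mathcal U\subset M_N(\A)$ be the group generated by the exponentials of special matrices. The conclusion of Lemma~\ref{expapprox} passes to products, and hence holds for every $U\in\mathcal U$. So it suffices to show that the coordinate column of $m^\flat$ is $U\epsilon_0$ for some $U\in\mathcal U$: the columns of $U$ and of its approximants then give the required bases. By subdividing the path, it suffices to find $\delta>0$ such that every unit column $v\in\A^N$ with $\|v-\epsilon_0\|<\delta$ belongs to $\mathcal U\epsilon_0$.

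For small $\delta$, the element $u=v_0(v_0^*v_0)^{-1/2}$ is a unitary near $1$, and $u=e^a$ for a skew-adjoint $a\in\A$. The unit column $vu^*$ has positive first entry $u|v_0|u^*$. So it has the form $((1-t)^{1/2},v')^{\mathrm T}$, where $v'\in\A^{N-1}$ and $t=v'^*v'$ is small. The function $f(t)=t^{-1/2}\arcsin t^{1/2}$ is holomorphic for $|t|<1$, and we set
\[
z=v'f(t)\quad\text{and}\quad X=\begin{pmatrix}0&-z^*\\z&0\end{pmatrix}.
\]
Then $X$ is special and $|z|:=(z^*z)^{1/2}=\arcsin t^{1/2}$. Summing the exponential series gives
\[
e^X\epsilon_0=\Big(\cos|z|,\ z\,\frac{\sin|z|}{|z|}\Big)^{\mathrm T}=vu^*.
\]
Thus $v=e^X\epsilon_0u=e^Xe^{a(E_{00}-E_{11})}\epsilon_0$ belongs to $\mathcal U\epsilon_0$.
\end{proof}

\section{Dilation matrices}\label{sec-matrices}

In this section $(G,\Lambda,\theta)=(\R^d,\Z^d,B)$. We write $\hat F(\xi)=\int F(x)e^{-2\pi ix\cdot\xi}\,dx$, and identify $a\in\A$ with the function $\sum_ka(k)e^{-2\pi ik\cdot\xi}$ on $\T^d=\R^d/\Z^d$. Set $A=B^t$, let $\sigma$ be the endomorphism of $\T^d$ induced by $A$, and let $\Gamma=\ker\sigma$. Then $\alpha(a)=a\circ\sigma$ and $L$ averages over the fibres of $\sigma$, so we have the system of \cite[Example~4.3]{aHR}. The elements $m_l$ are an orthonormal basis exactly when the matrices $N^{-1/2}(m_l(y+\omega))_{\omega\in\Gamma,\,l}$ are unitary. The relation $R_\phi=DR_\phi S_{m_0}$ and the definition of $\psi_l$ become
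\begin{equation}\label{scaling}
\hat\phi(A\xi)=N^{-1/2}m_0(\xi)\hat\phi(\xi)\quad\text{and}\quad\hat\psi_l(A\xi)=N^{-1/2}m_l(\xi)\hat\phi(\xi).
\end{equation}

\begin{thm}\label{Meyer}
Every dilation matrix has a real scaling function $\phi^\flat$ and an associated real wavelet $\psi_1^\flat,\dots,\psi_{N-1}^\flat$ whose Fourier transforms belong to $C_c^\infty(\R^d)$. Near $0$ we have $\hat\phi^\flat=1$ and $\hat\psi_l^\flat=0$.
\end{thm}

\begin{thm}\label{Daub}
For every dilation matrix and every $r\in\N$, there are a scaling function $\phi$ and an associated wavelet $\psi_1,\dots,\psi_{N-1}$ which are real, compactly supported and of class $C^r$. They can be chosen so that
\[
\int p(x)\phi(x)\,dx=p(0)\quad\text{and}\quad\int p(x)\psi_l(x)\,dx=0
\]
for all polynomials $p$ of degree at most $r$, and to be arbitrarily close in the $C^r$ norm to the functions of Theorem~\ref{Meyer}.
\end{thm}

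Both theorems depend on one inequality. We give the frequency space $\R^d$ the dual norm, so that $\|A^{-1}\|=\rho$ and $\|A\|=\mu$. Let $V(\xi)$ be the distance from $\xi$ to $\Z^d$, viewed also as a function on $\T^d$. Choose $\delta>0$ such that $V(\xi)=|\xi|$ for $|\xi|\leq\delta$, and set
\[
K=\{y\in\T^d:V(y)\leq\rho V(\sigma(y))\}.
\]
Then $K$ is compact and symmetric. It is a neighbourhood of $0$, since it contains every $\xi$ with $|A\xi|\leq\delta$. We also have $\sigma(K)=\T^d$: if $\xi$ is a shortest representative of $x\in\T^d$, then $A^{-1}\xi$ represents a point of $K$. We fix $\tau\in(\rho,1)$, and define $\beta>0$ by $\tau=\mu^{-\beta}$.

\begin{lemma}\label{decay}
Suppose that $m\in\A$ is a filter such that $h:=N^{-1/2}m$ satisfies $h(0)=1$ and has no zeros in $K$. Suppose that for some $n>d/\beta$ we have
\begin{equation}\label{keyineq}
|h(y)|V(y)^n\leq\tau^nV(\sigma(y))^n\quad\text{for all $y\in\T^d$.}
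\end{equation}
Then $\hat\phi(\xi):=\prod_{j\geq1}h(A^{-j}\xi)$ satisfies $|\hat\phi|\leq1$ and
\begin{equation}\label{decayest}
|\hat\phi(\xi)|\leq\big(\mu\delta^{\beta-1}V(\xi)|\xi|^{-\beta}\big)^n\quad\text{for $|\xi|>\delta$.}
\end{equation}
The function $\phi$ is real, $R_\phi$ is an isometry, $R_\phi=DR_\phi S_m$, and $\bigcup_jD^jR_\phi\ell^2(\Z^d)$ is dense in $L^2(\R^d)$.
\end{lemma}

\begin{proof}
Since $h$ is smooth and $h(0)=1$, the product converges locally uniformly. Its limit satisfies the first equation in \eqref{scaling} and $\hat\phi(-\xi)=\overline{\hat\phi(\xi)}$. Since $m$ is a filter, $|h|\leq1$.

Suppose that $|\xi|>\delta$, and let $j$ be the least positive integer such that $\eta:=A^{-j}\xi$ satisfies $|\eta|\leq\delta$. Then $V(\eta)=|\eta|>\delta/\mu$. Applying \eqref{keyineq} $j$ times gives
\[
V(\eta)^n|\hat\phi(\xi)|\leq V(\eta)^n\prod_{i=0}^{j-1}|h(A^i\eta)|\leq\tau^{nj}V(\xi)^n.
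\]
Since $|\xi|\leq\mu^j\delta$, we have $\tau^j\leq(\delta/|\xi|)^\beta$, and \eqref{decayest} follows.

To see that $R_\phi$ is isometric we use the usual maximum principle for transfer operators (see \cite{CR}). By \eqref{decayest}, $\Pi(x):=\sum_{k\in\Z^d}|\hat\phi(x+k)|^2$ is continuous on $\T^d$, and $\Pi(0)=1$. The scaling equation gives
\[
\Pi(x)=\sum_{\sigma(y)=x}|h(y)|^2\Pi(y),\quad\text{where}\quad\sum_{\sigma(y)=x}|h(y)|^2=1.
\]
Suppose that $\Pi$ attains its maximum at $x$, and choose $y\in K$ with $\sigma(y)=x$. Since $h(y)\neq0$, the maximum is also attained at $y$, and $V(y)\leq\rho V(x)$. Iterating shows that the maximum is $\Pi(0)$. The same argument applies to the minimum. So $\Pi\equiv1$, which says that the translates of $\phi$ are orthonormal.

Finally, suppose that $\hat F\in C_c(\R^d)$. For large $j$, $(D^{-j}F)^\wedge$ is supported in $(-\frac12,\frac12)^d$. Parseval's identity then shows that the projection of $F$ on $D^jR_\phi\ell^2(\Z^d)$ has squared norm $\int|\hat F(\xi)|^2|\hat\phi(A^{-j}\xi)|^2\,d\xi$. This converges to $\|F\|^2$, so the union is dense.
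\end{proof}

\begin{proof}[Proof of Theorem~\ref{Meyer}]
Consider the symmetric set
\[
O=\{y\in\T^d:V(y)<\tau V(\sigma(y))\}\cup\{0\}.
\]
It contains $K$, and it is open because $K$ is a neighbourhood of $0$. Its closure contains no nonzero point of $\Gamma$. Choose an even smooth function $b\geq0$ which is strictly positive on $K$ and vanishes off $O$. Since $\sigma(K)=\T^d$, we can define a filter in $\A$ by
\[
m^\flat(y)=b(y)\Big(\frac1N\sum_{\omega\in\Gamma}b(y+\omega)^2\Big)^{-1/2}.
\]
The function $h^\flat=N^{-1/2}m^\flat$ is identically $1$ near $0$, has no zeros in $K$, and vanishes off $O$. So it satisfies \eqref{keyineq} for \emph{every} $n$. Letting $n\to\infty$ in \eqref{decayest} shows that $\hat\phi^\flat$ has compact support. The product defining $\hat\phi^\flat$ is locally finite, so $\hat\phi^\flat$ is smooth, and it equals $1$ near $0$.

Since $m^\flat\geq0$, we can normalise the elements $(1-t)+tm^\flat$ to get a path of filters in $\A$ from $1$ to $m^\flat$. So Theorem~\ref{approx} extends $m^\flat$ to an orthonormal basis $\{m_l^\flat\}\subset\A$. Lemma~\ref{decay} and Proposition~\ref{Mallat} now give a wavelet, which is real and has $\hat\psi_l^\flat\in C_c^\infty(\R^d)$ by \eqref{scaling}. Since $\sum_l|m_l^\flat|^2=N$, the $m_l^\flat$ with $l\geq1$ vanish near $0$, and so do the $\hat\psi_l^\flat$.
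\end{proof}

\begin{proof}[Proof of Theorem~\ref{Daub}]
Fix $n>r$ such that $n\beta>r+d$. For $\varepsilon>0$, let $\{m_l\}$ be a basis of trigonometric polynomials which approximates $\{m_l^\flat\}$ as in Theorem~\ref{approx}. Each $\nabla_w$ is bounded by a multiple of $V^n$. So Lemma~\ref{Taylor} gives a constant $C$, independent of $\varepsilon$, such that
\begin{equation}\label{closeness}
|m_l(y)-m_l^\flat(y)|\leq C\varepsilon V(\sigma(y))^n\quad\text{for all $y$ and $l$.}
\end{equation}
Set $h=N^{-1/2}m_0$. Then $h(0)=1$, and for small $\varepsilon$ there are no zeros of $h$ in $K$. The inequality \eqref{keyineq} holds on $O$ because $|h|\leq1$. Off $O$ we have $m_0^\flat=0$, so \eqref{keyineq} follows from \eqref{closeness} as soon as $C\varepsilon(\max V)^n\leq\tau^n$. Thus Lemma~\ref{decay} and Proposition~\ref{Mallat} give a real scaling function $\phi$ and an associated wavelet. By \eqref{decayest}, $|\xi|^r\hat\phi(\xi)$ is integrable, so $\phi$ is of class $C^r$.

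The partial products for $\hat\phi$ are the Fourier transforms of finite measures supported on the points $\sum_{j=1}^pB^{-j}\nu_j$, where each $\nu_j$ lies in the finite support of the Fourier coefficients of $m_0$. These points lie in a fixed ball. The partial products converge boundedly, and hence as tempered distributions, so $\phi$ is supported in that ball. Each $\psi_l$ is a finite real combination of the functions $\phi(Bx-k)$, so it too is real, compactly supported and of class $C^r$.

Since $|h|$ and $|h^\flat|$ are at most $1$, \eqref{closeness} gives
\[
|\hat\phi(\xi)-\hat\phi^\flat(\xi)|\leq\sum_{j\geq1}|h(A^{-j}\xi)-h^\flat(A^{-j}\xi)|\leq C'\varepsilon|\xi|^n.
\]
By \eqref{scaling} and \eqref{closeness}, the same kind of bound holds for $\hat\psi_l-\hat\psi_l^\flat$. So $\hat\phi=1+O(|\xi|^n)$ and $\hat\psi_l=O(|\xi|^n)$ near $0$, which gives the moments. The bound \eqref{decayest} does not depend on $\varepsilon$, so dominated convergence shows that $\phi\to\phi^\flat$ and $\psi_l\to\psi_l^\flat$ in $C^r$ as $\varepsilon\to0$.
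\end{proof}

\begin{example}
For the quincunx matrix we have $N=2$ and $\Gamma=\{0,(\frac12,\frac12)\}$. In the Euclidean norm $\rho=2^{-1/2}$, and $K$ is the diamond $|y_1|+|y_2|\leq\frac12$. Theorem~\ref{Daub} gives, for every $r$, a single real function $\psi\in C_c^r(\R^2)$ such that the functions $2^{j/2}\psi(B^jx-k)$ are an orthonormal basis for $L^2(\R^2)$.
\end{example}

\begin{remark}
A familiar argument shows that no other real matrices can occur in Theorem~\ref{Daub}. Suppose that a real expanding matrix $B$ has a compactly supported scaling function $\phi$. Then each $\phi(x-k)$ is a finite combination of the $\phi(Bx-j)$, so there are trigonometric polynomials $p_k$ with $e^{-2\pi iBk\cdot\xi}\hat\phi(B^t\xi)=p_k(\xi)\hat\phi(\xi)$. Since $\hat\phi$ is analytic and nonzero, $p_k=e^{-2\pi iBk\cdot\xi}p_0$ and $p_0\neq0$. This forces $Bk\in\Z^d$.
\end{remark}

\section{Nilpotent groups}

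We now return to the general system $(G,\Lambda,\theta)$ of \S\ref{setup}.

\begin{thm}\label{nil}
For every $r_0\in\N$ there are a scaling function $\phi$ and an associated wavelet $\psi_1,\dots,\psi_{N-1}$ for $(G,\Lambda,\theta)$ which are real, compactly supported and of class $C^{r_0}$.
\end{thm}

Theorem~\ref{approx} is still available, but we need substitutes for the filter $m^\flat$ and the pointwise inequality \eqref{keyineq}. We fix integers
\[
r>r_0+\tfrac12\dim G\quad\text{and}\quad n\geq1\text{ such that }4\rho^n\mu^r<1.
\]
From now on $\nabla$ and $\jet$ refer to this $n$, and constants $C$ may depend on $n$ and $r$. We view an orthonormal basis for $\g$ as right-invariant vector fields, and let $H^r$ be the space of functions whose derivatives of order at most $r$ along these fields are in $L^2(G)$, with its Hilbert norm. Then $H^r\subset C^{r_0}(G)$, and $D$ has norm at most $\mu^r$ on $H^r$.

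We use the operator $Q=R_q$ and the element $y\in\R[\Lambda]$ of Proposition~\ref{propQ}. Here $q\in C_c^\infty(G)$, the function $Qf$ extends $f$ from $\Lambda$ to $G$, and $S_yf$ is the restriction of $(Qf)\circ\theta^{-1}$ to $\Lambda$. Our first lemma is a version of the cascade algorithm.

\begin{lemma}\label{cascade}
Let $z\in\R[\Lambda]$. Suppose that $R_0=R_{\phi_0}$ is bounded from $\ell^2(\Lambda)$ to $H^r$, and that $\int_{|x|>t}|\phi_0|^2$ decays faster than every power of $t$. Suppose that there are constants $C$ and $\kappa<\mu^{-r}$ such that
\[
\|\nabla S_z^jf\|_2\leq C\kappa^j\|\nabla f\|_2\quad\text{and}\quad\|(DR_0S_z-R_0)f\|_{H^r}\leq C\|\nabla f\|_2
\]
for all $j\geq0$ and $f$. Then the operators $D^jR_0S_z^j:\ell^2(\Lambda)\to H^r$ converge in norm to an operator $R=R_\phi$, and $\phi$ has compact support. We have $R=DRS_z$, and $\|(R-R_0)f\|_{H^r}\leq C'\|\nabla f\|_2$ for some constant $C'$.
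\end{lemma}

\begin{proof}
Set $R_j=D^jR_0S_z^j$. Then $R_{j+1}-R_j=D^j(DR_0S_z-R_0)S_z^j$, so
\[
\|(R_{j+1}-R_j)f\|_{H^r}\leq C^2(\kappa\mu^r)^j\|\nabla f\|_2.
\]
Each $R_j$ commutes with right translation by $\Lambda$, and $R_{j+1}=DR_jS_z$. This gives everything except the compact support of $\phi=R\delta_e$.

The function $S_z^j\delta_e$ has $\ell^1$ norm at most $\|z\|_0^j$. It is supported on products $g=g_1\theta(g_2)\cdots\theta^{j-1}(g_j)$ with each $g_i$ in the support of $z$, and these satisfy $|\theta^{-j}(g)|\leq b$ for a constant $b$ independent of $j$. If $|x|>b+1$, then $|\theta^j(x)g^{-1}|>\rho^{-j}$ for all such $g$. Hence
\[
\Big(\int_{|x|>b+1}|R_j\delta_e|^2\Big)^{1/2}\leq\|z\|_0^j\Big(\int_{|x|>\rho^{-j}}|\phi_0|^2\Big)^{1/2}\to0.\qedhere
\]
\end{proof}

The next proposition replaces \eqref{keyineq}. It produces an interpolating element of $M_L$ rather than a filter.

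\begin{prop}\label{energy}
There are $c\in\R[\Lambda]$ with $L(c)=1$, and a seminorm $p$ on $\ell^2(\Lambda)$ equivalent to $f\mapsto\|\nabla f\|_2$, such that
\[
p(S_cf)\leq3N^{1/2}\rho^np(f)\quad\text{and}\quad\|(QS_cf)\circ\theta-Qf\|_{H^r}\leq C\|\nabla f\|_2.
\]
\end{prop}

\begin{proof}
Set $\lambda=(2N\rho^{2n})^{-1}$, and define quadratic forms on $\ell^2(\Lambda)$ by
\[
W_0(f)=\|\nabla f\|_2^2,\qquad W_{k+1}(f)=W_0(f)+\lambda\inf\{W_k(u):u\circ\theta=f\}.
\]
The restrictions $u_j$ of $(Qf)\circ\theta^{-j}$ to $\Lambda$ satisfy $u_0=f$ and $u_{j+1}\circ\theta=u_j$. So Proposition~\ref{propQ}(a) gives a constant $C_0\geq1$, independent of $k$, such that
\[
W_0(f)\leq W_k(f)\leq\sum_{j=0}^k\lambda^j\|\nabla u_j\|_2^2\leq C_0W_0(f).
\]
If $W_{k+1}\leq(1+t)W_k$ for some $t\geq0$, then the recursion gives
\[
W_{k+2}\leq W_{k+1}+t(W_{k+1}-W_0)\leq\big(1+t(1-C_0^{-1})\big)W_{k+1}.
\]
Since $W_1\leq C_0W_0$, it follows that $W_{k+1}\leq2W_k$ for large $k$.

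Next we find the minimisers. Let $\CC$ be the norm closure of $\R[\Lambda]$ in $C^*(\Lambda)$. We claim that $W_k(u)=(M_k\nabla u\,|\,\nabla u)$ for a matrix $M_k\geq1$ over $\CC$. This holds for $k=0$; suppose that it holds for $k$. The row $J=(S_{k_1},\dots,S_{k_{N-1}})$ is an isometry onto the functions which vanish on $\theta(\Lambda)$. So the solutions of $u\circ\theta=f$ are the elements $S_yf+Jv$. The operator $\Delta=J^*\nabla^*M_k\nabla J$ is a positive matrix over $\CC$, and it is invertible by Proposition~\ref{propQ}(b). By Proposition~\ref{propQ}(d) we have $\nabla S_y=T\nabla$, where the entries of $T$ have the form $S_b$ with $b\in\R[\Lambda]$. So the infimum defining $W_{k+1}(f)$ is attained at
\[
X_kf=S_yf+JT_k\nabla f,\quad\text{where}\quad T_k=-\Delta^{-1}J^*\nabla^*M_kT.
\]
Since $S_b^*aS_{b'}=L(b^*ab')$, the matrix $T_k$ has entries in $\CC$. We have $\nabla X_k=T_k'\nabla$ for $T_k'=T+\nabla JT_k$, so $M_{k+1}:=1+\lambda T_k'^*M_kT_k'$ is also a matrix over $\CC$. This proves the claim.

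Now fix $k$ with $W_{k+1}\leq2W_k$, and set $p=W_k^{1/2}$. Then
\[
p(X_kf)^2\leq\lambda^{-1}W_{k+1}(f)\leq4N\rho^{2n}p(f)^2.
\]
Choose a matrix $\tilde T$ over $\R[\Lambda]$ close to $T_k$ in norm. Then $S_y+J\tilde T\nabla=S_c$ for some $c\in\R[\Lambda]$, and $L(c)=L(y)=1$. We have
\[
p(S_cf-X_kf)\leq C\|\tilde T-T_k\|\,p(f),
\]
so the first estimate holds if $\tilde T$ is close enough to $T_k$. The second follows from Proposition~\ref{propQ}(c), because $Q:\ell^2(\Lambda)\to H^r$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nil}]
We take $c$ and $p$ from Proposition~\ref{energy}, and apply Lemma~\ref{cascade} with $z=N^{-1/2}c$, $R_0=Q$ and $\kappa=3\rho^n$. This gives a real, compactly supported function $\Phi$ such that $R_\Phi:\ell^2(\Lambda)\to H^r$ is bounded, and
\begin{equation}\label{Phi}
R_\Phi=N^{-1/2}DR_\Phi S_c,\qquad\|(R_\Phi-Q)f\|_{H^r}\leq C\|\nabla f\|_2.
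\end{equation}
Since $L(c)=1$, each approximant $(QS_c^jf)\circ\theta^j$ agrees with $f$ on $\Lambda$, and hence so does $R_\Phi f$.

We claim that $R_\Phi$ is bounded below as an operator into $L^2(G)$. Let $U$ be a small ball around $e$. Since $r>\frac12\dim G$, for each $\eta>0$ there is a constant $C_\eta$ such that
\[
|F(e)|^2\leq\eta\|F\|_{H^r(U)}^2+C_\eta\|F\|_{L^2(U)}^2.
\]
Summing over the right translates of $F=R_\Phi f$ gives $\|f\|_2^2\leq C\eta\|f\|_2^2+C_\eta\|R_\Phi f\|_{L^2}^2$, and taking $\eta$ small proves the claim.

So the Gram operator $\gamma:=R_\Phi^*R_\Phi$ for the $L^2$ inner product is positive and invertible. It belongs to $\R[\Lambda]$ because $\Phi$ has compact support, and hence $\gamma^t\in\A$ for all real $t$. Set
\[
R^\flat=R_\Phi\gamma^{-1/2}\quad\text{and}\quad m^\flat=N^{-1/2}\gamma^{1/2}c\,\alpha(\gamma^{-1/2})\in\A.
\]
Then $R^\flat$ is an isometry into $L^2(G)$, and \eqref{Phi} gives $R^\flat=DR^\flat S_{m^\flat}$. Thus $S_{m^\flat}$ is an isometry, and $m^\flat$ is a filter. Since $\jet(\nabla_w\gamma^{\pm1/2})=0$, \eqref{Taylorest} gives
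\begin{equation}\label{gammaest}
\|\nabla\gamma^{\pm1/2}f\|_2\leq C\|\nabla f\|_2.
\end{equation}
So the seminorm $p^\flat(f):=p(\gamma^{-1/2}f)$ is equivalent to $\|\nabla f\|_2$, and it satisfies $p^\flat(S_{m^\flat}f)\leq3\rho^np^\flat(f)$.

For $t\in[0,1]$, set $c_t=(1-t)+tc$ and $z_t=\gamma^{t/2}c_t\alpha(\gamma^{-t/2})$. Since $S_1^*S_{c_t}=L(c_t)=1$, the operator $S_{z_t}=\gamma^{t/2}S_{c_t}\gamma^{-t/2}$ is bounded below. Hence $z_t\cdot\langle z_t,z_t\rangle^{-1/2}$ is a path of filters in $\A$ from $1$ to $m^\flat$. For each $\varepsilon>0$, Theorem~\ref{approx} and \eqref{Taylorest} now give an orthonormal basis $\{m_l\}\subset\R[\Lambda]$ such that
\[
\|(S_{m_0}-S_{m^\flat})f\|_2\leq C\varepsilon\|\nabla f\|_2,
\]
with $C$ independent of $\varepsilon$. Since $p^\flat$ is dominated by a multiple of the $\ell^2$ norm, we can fix $\varepsilon$ so small that
\[
p^\flat(S_{m_0}f)\leq4\rho^np^\flat(f)\quad\text{for all $f$.}
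\]

We now apply Lemma~\ref{cascade} a second time, with $z=m_0$, $R_0=R^\flat$ and $\kappa=4\rho^n$. The remaining hypotheses hold because $R^\flat\delta_e=\sum_g\gamma^{-1/2}(g)\Phi_g$ decays rapidly, and $DR^\flat S_{m_0}-R^\flat=DR^\flat(S_{m_0}-S_{m^\flat})$. We get a real, compactly supported $\phi\in H^r$ such that $R_\phi=DR_\phi S_{m_0}$. As a norm limit of isometries into $L^2(G)$, the operator $R_\phi$ is an isometry. The estimate in the lemma, \eqref{Phi} and \eqref{gammaest} give
\begin{equation}\label{nearQ}
\|R_\phi\gamma^{1/2}f-Qf\|_{L^2}\leq\|(R_\phi-R^\flat)\gamma^{1/2}f\|_{L^2}+\|(R_\Phi-Q)f\|_{L^2}\leq C\|\nabla f\|_2.
\end{equation}

It remains to check density. Let $F\in C_c^\infty(G)$, and let $f_j$ be the restriction of $N^{-j/2}F\circ\theta^{-j}$ to $\Lambda$. Then
\[
(D^jQf_j)(x)=\sum_gF(\theta^{-j}(g))\,q(\theta^j(x)g^{-1}).
\]
Since $q$ has compact support and $Q1=1$, these functions converge uniformly to $F$, with supports in a fixed compact set. The function $\nabla f_j$ is supported on $O(N^j)$ points, and by \eqref{diffest} its values are $O(N^{-j/2}\rho^{nj})$. So $\|\nabla f_j\|_2\to0$, and \eqref{nearQ} shows that $D^jR_\phi\gamma^{1/2}f_j\to F$ in $L^2(G)$.

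Proposition~\ref{Mallat} now applies. Each $\psi_l=DR_\phi m_l$ is a finite real combination of the functions $D(\phi_g)$, and hence is real, compactly supported and of class $C^{r_0}$.
\end{proof}

\begin{example}
Let $G$ be the Heisenberg group, realised as $\R^3$ with the product $(x,y,z)(x',y',z')=(x+x',y+y',z+z'+xy')$. Take $\Lambda=\Z^3$ and $\theta(x,y,z)=(2x,2y,4z)$, so that $N=16$. For every $r_0$, Theorem~\ref{nil} gives $15$ real functions in $C_c^{r_0}(G)$ whose translates and dilates are an orthonormal basis for $L^2(G)$.
\end{example}

\appendix

\section{Interpolation on nilpotent groups}

In the proof of Theorem~\ref{nil} we needed a smooth way to extend functions from $\Lambda$ to $G$, with errors controlled by $n$th differences. The construction is of a standard kind, but we do not know a reference in this generality.

\begin{prop}\label{propQ}
Fix $n\geq1$ and $r\geq0$. There is a real function $q\in C_c^\infty(G)$ such that $Qf:=\sum_gf(g)q_g$ satisfies $(Qf)|_\Lambda=f$ and $Q1=1$. The element $y:=(q\circ\theta^{-1})|_\Lambda$ of $\R[\Lambda]$ satisfies $L(y)=1$ and $S_yf=((Qf)\circ\theta^{-1})|_\Lambda$. The function $q$ can be chosen so that, for some constant $C$ and all $f\in\ell^2(\Lambda)$,
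\begin{enumerate}
\item $\big\|\nabla\big(((Qf)\circ\theta^{-j})|_\Lambda\big)\big\|_2^2\leq CN^j\rho^{2nj}\|\nabla f\|_2^2$ for all $j\geq0$;
\item $\|f\|_2\leq C\|\nabla f\|_2$ if $f$ vanishes on $\theta(\Lambda)$;
\item $\|(QS_yf)\circ\theta-Qf\|_{H^r}\leq C\|\nabla f\|_2$;
\item $\nabla S_y=T\nabla$ for a matrix $T$ whose entries have the form $S_b$ with $b\in\R[\Lambda]$.
\end{enumerate}
\end{prop}

We begin with the polynomials. Let $\PP$ be the space of functions $p:\Lambda\to\R$ whose linear extensions to $\R[\Lambda]$ vanish on $I^n$. It is finite-dimensional, contains the constants, and is invariant under translations and under $p\mapsto p\circ\theta$. Since $(a*p)(x)=p(a^*x)$ and $I^n$ is a self-adjoint ideal, we have $\nabla p=0$ for $p\in\PP$. Conversely, if $a\in\R[\Lambda]$ and $(a*p)(e)=0$ for all $p\in\PP$, then $a\in I^n$.

We use two theorems of Malcev \cite[Chapter~II]{R}. Every homomorphism of $\Lambda$ into a simply connected nilpotent Lie group extends continuously to $G$; and a function on $G$ which is polynomial in exponential coordinates is determined by its values on $\Lambda$. The first extends the natural map $\Lambda\to1+I/I^n$ to a homomorphism $\pi$ on $G$. So each $p\in\PP$ extends to the polynomial $\tilde p=p\circ\pi$. By the second, $p\mapsto\tilde p$ commutes with translation by $\Lambda$ and with composition by $\theta$. Any product of $n$ elements of $I/I^n$ is zero. Hence $\tilde p$ is annihilated by every product of $n$ right-invariant vector fields, and $(\tilde p\circ\theta^{-1})|_\Lambda$ belongs to $\PP$.

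\begin{lemma}\label{local}
Suppose that $\mathcal Kf(x)=\sum_{g\in\Lambda}k(x,g)f(g)$ for $x$ in a subset of $G$, where $k$ is bounded and vanishes when $|xg^{-1}|>b$. If $\mathcal K$ annihilates $\PP$, then there are constants $C$ and $b'$ such that
\[
|\mathcal Kf(x)|^2\leq C\sum_{|xg^{-1}|\leq b'}|\nabla f(g)|^2\quad\text{for all $f$ and $x$.}
\]
\end{lemma}

\begin{proof}
Right translation by $\Lambda$ preserves $\PP$ and commutes with $\nabla$. So we may assume that $x$ lies in a fixed compact set. Then $\mathcal Kf(x)=(a*f)(e)$, where $a(g)=k(x,g^{-1})$ is uniformly bounded and supported in a fixed finite set. Since $\mathcal K$ annihilates $\PP$, we have $a\in I^n$. By Lemma~\ref{Taylor}, $a=\sum_wb_w(a)\nabla_w$, and the $b_w(a)$ are uniformly bounded and supported in a fixed finite set.
\end{proof}

We also need to estimate differences by derivatives. For smooth $F$, write $|\partial^nF|$ for the largest modulus of its $n$th-order derivatives along our basis of right-invariant fields. Then there are constants $C$ and $b$ such that
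\begin{equation}\label{diffest}
\big|\nabla(F\circ\theta^{-j})(g)\big|\leq C\rho^{nj}\sup\big\{|\partial^nF(x)|:|x\,\theta^{-j}(g)^{-1}|\leq b\big\}
\end{equation}
for all $F$, $j\geq0$ and $g\in\Lambda$. Indeed, each entry on the left is an $n$-fold difference of $F$ at $\theta^{-j}(g)$, with steps $\theta^{-j}(s_i)=\exp Z_i$ and $|Z_i|\leq C\rho^j$. We write each difference as the integral over $[0,1]$ of a left translate of the derivative along $Z_i$. Moving the translations past the derivatives replaces each $Z_i$ by $\Ad(x)Z_i$ with $x$ in a fixed compact set, and \eqref{diffest} follows.

\begin{proof}[Proof of Proposition~\ref{propQ}]
Choose a finite set $\Omega\subset\Lambda$ containing $e$ on which restriction is injective on $\PP$. Choose a linear left inverse $f\mapsto\sum_{h\in\Omega}f(h)p_h$ for the restriction map, with $p_h\in\PP$. By adding constant functions to the $p_h$, we may assume that $\sum_hf(h)p_h(e)=f(e)$ for every $f$. Choose a real $\chi\in C_c^\infty(G)$ which vanishes on $\Lambda\setminus\{e\}$ and satisfies $\sum_g\chi_g=1$. For $q(x):=\sum_{h\in\Omega}\chi(xh)\tilde p_h(xh)$ we have
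\[
Qf(x)=\sum_{g\in\Lambda}\chi(xg^{-1})\sum_{h\in\Omega}f(hg)\,\tilde p_h(xg^{-1}).
\]
This formula shows that $(Qf)|_\Lambda=f$ and that $Qp=\tilde p$ for $p\in\PP$. The assertions about $y$ follow from the definitions. For $p\in\PP$, the function $S_yp=(\tilde p\circ\theta^{-1})|_\Lambda$ belongs to $\PP$, and its polynomial extension is $\tilde p\circ\theta^{-1}$.

For (a), each $n$th-order derivative of $Qf$ is given by an operator to which Lemma~\ref{local} applies. With \eqref{diffest}, this bounds $|\nabla((Qf)\circ\theta^{-j})(g)|^2$ by $C\rho^{2nj}$ times the sum of $|\nabla f|^2$ over a ball of fixed radius around $\theta^{-j}(g)$. The group $\theta^{-j}(\Lambda)$ is a union of $N^j$ cosets $h\Lambda$ with representatives $h$ in a fixed compact set. So each point of $\Lambda$ lies in $O(N^j)$ of these balls, and summing over $g$ gives (a).

For (b), we apply Lemma~\ref{local} to $f\mapsto f-S_y(f\circ\theta)$. This operator annihilates $\PP$, and it fixes every function which vanishes on $\theta(\Lambda)$. For (c), we apply the lemma to each derivative of order at most $r$ of $(QS_yf)\circ\theta-Qf$, and integrate over $G$. These operators annihilate $\PP$ because $(QS_yp)\circ\theta=\tilde p=Qp$.

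For (d), let $a_{w,i}=\langle k_i,\nabla_wy\rangle\in\R[\Lambda]$. For every function $f$ on $\Lambda$ we have
\[
\nabla_w*S_yf=\sum_iS_{k_i}(a_{w,i}*f),
\]
and the summands have disjoint supports. The left-hand side vanishes for $f\in\PP$, so each $a_{w,i}$ belongs to $I^n$. Lemma~\ref{Taylor} gives $a_{w,i}=\sum_{w'}b_{w'}(a_{w,i})\nabla_{w'}$ with coefficients in $\R[\Lambda]$. Since $S_{k_i}b=S_{k_i\alpha(b)}$, this proves (d).
\end{proof}

\end{document}
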